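# Optimal Rate List Decoding from Interleaved Codes and Random Checks

Claude

*Autonomous unpublished manuscript*

## Abstract

Guruswami and Xing gave a Monte Carlo construction of codes of rate $R$ that can be list decoded in polynomial time from a fraction $1-R-\varepsilon$ of errors, with list size $O(1/(R\varepsilon))$ and alphabet size $\exp(O(\log(1/\varepsilon)/\varepsilon^2))$. We prove their theorem, with list size $O(1/\varepsilon)$, from two short lemmas. The first writes down, directly from the received word, a small set of vectors whose span contains all nearby messages of an interleaved algebraic-geometric code. The second is a union bound showing that two random checks appended to the message prune this span. The proof needs no folding, automorphisms, power series expansions, functional equations or hierarchical evasive sets.

Applying the same two lemmas to blocks of doubling size lowers the alphabet size to $\exp(O(\log^2(1/\varepsilon)/\varepsilon))$, which is optimal up to the logarithmic factors in the exponent.

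## 1 Introduction

A code of block length $N$ and rate $R$ over an alphabet $\Sigma$ is an injective map from a set of $|\Sigma|^{RN}$ messages to $\Sigma^N$. It is $(\tau,\ell)$-list decodable if, for every $y\in\Sigma^N$, at most $\ell$ messages have an encoding that differs from $y$ in at most $\tau N$ positions. A list decoder has to find these messages given $y$.

With short lists, one cannot go beyond $\tau=1-R$. Random codes reach $\tau=1-R-\varepsilon$ with list size $O(1/\varepsilon)$ and alphabet size $\exp(O(1/\varepsilon))$ [Eli91], and an alphabet of size $\exp(\Omega(1/\varepsilon))$ is necessary. No efficient decoder is known for random codes. Guruswami and Rudra [GR08] were the first to reach this radius in polynomial time. Guruswami and Xing [GX12] then did so with list and alphabet sizes that are both close to those of random codes. Our purpose is to give a simple proof of their theorem, in the following slightly stronger form.

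**Theorem 1.1** (Main). *Let $R,\varepsilon\in(0,1)$. For infinitely many $N$, a randomized algorithm samples a code of block length $N$, rate at least $R$ and alphabet size $\exp(O(\log(1/\varepsilon)/\varepsilon^2))$ that is $(1-R-\varepsilon,\,40/\varepsilon)$-list decodable with probability $1-2^{-\Omega(N)}$. Sampling, encoding and list decoding take time $O_\varepsilon(N^c)$, where $c$ is an absolute constant.*

As in [GX12], the only randomness is in sampling the code. The encoder and decoder are deterministic, and a successfully sampled code works for every received word. The bound on the alphabet size is asymptotic as $\varepsilon\to0$.

With a little more work, the method also gives a smaller alphabet.

**Theorem 1.2.** *Theorem 1.1 holds with alphabet size $\exp(O(\log^2(1/\varepsilon)/\varepsilon))$.*

Guruswami and Xing [GX22] ask whether alphabet size $\exp(O(1/\varepsilon))$ can be attained, and remark that the known constructions all need $\exp(\Omega(1/\varepsilon^2))$. We are not aware of an earlier efficiently decodable construction below that bound.

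### 1.1 Prior and related work

The proof in [GX12] folds a code from the Garcia-Stichtenoth tower along an automorphism. Its decoder interpolates a functional equation for the message, and solves it in power series at a rational place to obtain a "periodic" subspace. This subspace is pruned, prefix by prefix, with a hierarchical subspace-evasive set. The journal version [GX22] simplifies these sets and keeps the outline.

The closest work to ours is on codes with evaluation points in a subfield, which are the same as interleaved codes. For these, Guruswami and Xing [GX13] confine the list to a subspace of small relative dimension, by analyzing a functional equation in the Frobenius conjugates of the message. Guo and Ron-Zewi [GRZ22] show that this subspace has a block-triangular-Toeplitz structure, and that a random linear subspace meets all such subspaces in constant dimension. They also make the construction explicit, with list size $\exp(\mathrm{poly}(1/\varepsilon))$. So our Corollary 3.2 is known in substance. Our contribution is Lemma 3.1, which replaces the algebraic analysis by a single identity, and whose sharper form leads to Theorem 1.2.

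Our pruning step adapts known ideas. Pre-coding into a pseudorandom subspace-evasive set is due to Guruswami [Gur11]. Evading only the subspaces that the decoder can produce is from [GX12], and the random linear version is in [GRZ22]. Hashes and random subcodes are used to shorten lists in [Gur03, RW15].

Other routes to radius $1-R-\varepsilon$ use expanders [GR08, KRSW18, JMST25, ST25] or Reed-Solomon codes and their folded versions [CZ25, BCPZZ26]. To our knowledge, none of them attains the alphabet size of Theorem 1.1.

### 1.2 Our techniques

**Algebraic ideas.** We encode a message as the values of an $m$-tuple $f$ of low-degree functions. Suppose the set $E$ of correctly received positions were known. Then each message symbol would be a linear combination of the received symbols in $E$. If $E$ has about $\varepsilon N$ points to spare, one vector of coefficients recovers a whole block of about $\varepsilon N$ message symbols, after a rescaling that does not depend on $E$. We do not know this vector, but it has only $N$ entries. The block therefore lies in a known space of dimension at most $N$, whereas it has about $m\varepsilon N$ coordinates.

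Such coefficient vectors are familiar as recombination vectors in multiplicative and packed secret sharing [FY92, CDM00, CC06]. That the components of $f$ share their error positions is the usual starting point for decoding interleaved codes [BKY03].

**Pseudorandomness.** We append two checks to the message. A random linear check lets Gaussian elimination cut the space down to dimension $O(1/\varepsilon)$, which we can search exhaustively. A check drawn from an $O(1/\varepsilon)$-wise independent family then leaves only $O(1/\varepsilon)$ candidates. The same union bound analyzes both, and it uses nothing about the space except its size.

### 1.3 Organization

Section 2 states the standard facts about algebraic-geometric codes that we need. The two lemmas are proved in Sections 3 and 4, and Section 5 deduces Theorem 1.1. Section 6 proves Theorem 1.2 and is not needed for Theorem 1.1.

## 2 Low-degree functions over a small field

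We need spaces of functions that behave like polynomials of bounded degree, on a domain much larger than the field. We take them from the same published results as [GX12].

**Fact 2.1** ([GS96, SAK+01]). *Let $r$ be a prime power and $e\ge2$. The $e$-th function field of the Garcia-Stichtenoth tower over $\mathbb F_{r^2}$ has genus at most $r^e$, a rational place $P_\infty$, and $(r-1)r^e$ further specified rational places. Generator matrices for the codes obtained by evaluating the Riemann-Roch spaces $\mathcal L(aP_\infty)$ at these places can be computed in polynomial time.*

**Notation.** Throughout, $\delta\le1/16$ is a power of $1/2$, $e\ge2$ is a growing integer, and
$$r=4/\delta,\qquad q=r^2,\qquad u=r^e,\qquad N=u/\delta .$$
We write $\mathbb F=\mathbb F_q$. "Efficiently" means in time $O_\delta(N^c)$ for an absolute constant $c$.

Since $2N\le(r-1)r^e$, we can fix a set $X$ of $2N$ of the evaluation places in Fact 2.1. Let $L_a$ be the linear space of functions $X\to\mathbb F$ given by $\mathcal L(aP_\infty)$. A basis of $L_a$ can be found efficiently for $a\le N$. We use only the following three properties.

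- **(P1)** If $f\in L_a$ and $f'\in L_b$, then $ff'\in L_{a+b}$.
- **(P2)** A nonzero function in $L_a$ has at most $a$ zeros.
- **(P3)** If $B\subseteq X$ and $a\ge|B|+2u$, then every function $B\to\mathbb F$ extends to a function in $L_a$.

The first holds because pole orders add. The second holds because a nonzero function has as many zeros as poles. For the third, the genus is at most $u$, so the Riemann-Roch theorem [Sti93] shows that vanishing on $B$ lowers the dimension of $\mathcal L(aP_\infty)$ by exactly $|B|$.

## 3 Interleaved codes from the Garcia-Stichtenoth tower

### 3.1 The code

Let $m\ge1$ be an integer, and let $\kappa$ be a multiple of $u$ with $4u<\kappa<N-5u$. Put $k=\kappa+2u$. Fix disjoint sets $T,V\subseteq X$ with $|T|=\kappa$ and $|V|=N$. We regard an element of $L_k^m$ as a function $X\to\mathbb F^m$.

**Definition 1** (Interleaved code). *Given $z:T\to\mathbb F^m$, let $f_z\in L_k^m$ be an extension of $z$, chosen by a fixed linear rule. The encoding of $z$ is $\mathsf{Enc}(z)=f_z|_V$.*

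The extension exists by (P3) and is found by Gaussian elimination. The map $\mathsf{Enc}$ is injective by (P2), since $k<N$. The code has block length $N$ and alphabet $\mathbb F^m$.

We say that $z$ is *close* to a received word $y:V\to\mathbb F^m$ if $\mathsf{Enc}(z)$ and $y$ agree on more than $\kappa+5u=k+3u$ points.

### 3.2 Confining the close messages to a subspace

The following lemma is the whole algebraic part of the proof.

**Lemma 3.1.** *Given $B\subseteq T$, $S\subseteq X$ and $y:S\to\mathbb F^m$, one can efficiently compute a linear subspace $W(y,B)\subseteq(\mathbb F^m)^B$ of dimension at most $|S|$ with the following property. If $f\in L_k^m$ agrees with $y$ on more than $k+|B|+2u$ points, then $f|_B\in W(y,B)$.*

*Proof.* Let $d=|B|+2u$. For each $t\in B$, use (P3) to find $A_t\in L_d$ that equals $1$ at $t$ and $0$ on the rest of $B$. Define $W(y,B)$ to be the span of the vectors
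$$w_p=\big(A_t(p)\,y(p)\big)_{t\in B},\qquad p\in S .$$

Suppose $f$ agrees with $y$ on a set $E$ with $|E|>k+d$. By (P2), restriction to $E$ is injective on $L_{k+d}$. Hence every linear functional on $L_{k+d}$ is a combination of evaluations at points of $E$. In particular, there are scalars $\lambda_p$ such that
$$\sum_{t'\in B}\varphi(t')=\sum_{p\in E}\lambda_p\,\varphi(p)\qquad\text{for all }\varphi\in L_{k+d}.$$
By (P1), we may apply this to each of the $m$ components of $A_tf$. This gives
$$f(t)=\sum_{p\in E}\lambda_pA_t(p)f(p)=\sum_{p\in E}\lambda_pA_t(p)\,y(p)\qquad\text{for every }t\in B .$$
The scalars do not depend on $t$, so $f|_B=\sum_{p\in E}\lambda_pw_p$. □

**Corollary 3.2.** *Given $y:V\to\mathbb F^m$, one can efficiently compute a linear subspace $W_y\subseteq(\mathbb F^m)^T$ of dimension at most $N/\delta$ that contains every $z$ close to $y$.*

*Proof.* Split $T$ into $\kappa/u\le1/\delta$ blocks $B$ of size $u$, and let $W_y$ be the product of the spaces $W(y,B)$. If $z$ is close to $y$, then Lemma 3.1 applies to $f_z$ and each block. □

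## 4 Evasive sets from random checks

A random function $h:\mathbb F^K\to\mathbb F^\rho$ is *$\ell$-wise independent* if its values at any $\ell$ distinct points are uniform and independent. Such a function can be sampled and evaluated in time polynomial in $K,\rho,\ell$ and $\log q$, as follows. Write inputs as bit strings, and view them as elements of $\mathbb F_{2^n}$ for some $n\ge\max(K,\rho)\log_2q$. Evaluate a uniformly random polynomial of degree less than $\ell$ over this field, and keep the first $\rho\log_2q$ bits. (One can take $n=2\cdot3^j$, for which $Y^n+Y^{n/2}+1$ is irreducible over $\mathbb F_2$ [vL99].)

For $W\subseteq\mathbb F^K\times\mathbb F^\rho$ and $\phi:\mathbb F^K\to\mathbb F^\rho$, write
$$W[\phi]=\{x:(x,\phi(x))\in W\}.$$

**Lemma 4.1.** *Let $\mathcal F$ be a family of at most $q^M$ subsets of $\mathbb F^K\times\mathbb F^\rho$, each of size at most $q^{\rho/2}$. Let $\ell\ge4M/\rho$ be a positive integer. Each of the following holds with probability at least $1-q^{-M}$.*

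*(a) For a uniformly random linear map $G:\mathbb F^K\to\mathbb F^\rho$, the span of $W[G]$ has dimension less than $\ell$ for all $W\in\mathcal F$.*

*(b) For an $\ell$-wise independent $h:\mathbb F^K\to\mathbb F^\rho$, we have $|W[h]|<\ell$ for all $W\in\mathcal F$.*

*Proof.* If the conclusion fails, some $W\in\mathcal F$ contains points $(x_1,v_1),\dots,(x_\ell,v_\ell)$ such that the random map sends each $x_i$ to $v_i$. Here the $x_i$ are linearly independent in case (a), and distinct in case (b). In both cases, a fixed choice of such points has this property with probability $q^{-\rho\ell}$. There are at most $q^{M+\rho\ell/2}$ choices of $W$ and the points. So the probability of failure is at most $q^{M-\rho\ell/2}\le q^{-M}$. □

## 5 Combining interleaved codes and random checks

**Theorem 5.1.** *Let $\delta,q,u,N,\kappa$ be as in Sections 2 and 3, and let $m=1/\delta^2$. One can efficiently sample an efficiently encodable code of block length $N$ over $\mathbb F^m$, of rate at least $(\kappa-4u)/N$, for which the following holds with probability $1-2^{-\Omega(N)}$. For every received word $y$, fewer than $2/\delta$ messages have an encoding that agrees with $y$ in more than $\kappa+5u$ positions, and a deterministic algorithm finds them efficiently.*

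*Proof.* **The code.** Put
$$\rho=2mu=2N/\delta,\qquad K=m\kappa-2\rho=m(\kappa-4u),\qquad \ell=2/\delta .$$
Identify $(\mathbb F^m)^T$ with $\mathbb F^K\times\mathbb F^\rho\times\mathbb F^\rho$. Sample a uniformly random linear map $G$ and an $\ell$-wise independent function $h$, both from $\mathbb F^K$ to $\mathbb F^\rho$. Encode $x\in\mathbb F^K$ as
$$\mathsf{Enc}\big(x,\;Gx,\;h(x)\big).$$
This map is injective, and its rate is $K/(mN)=(\kappa-4u)/N$.

**The good event.** Take $W_y$ from Corollary 3.2. Let $U_y$ be its projection to the first and second factors, and $U'_y$ its projection to the first and third. These spaces do not depend on $G$ or $h$, and have size at most $q^{N/\delta}=q^{\rho/2}$. There are $q^{mN}$ received words, and $\rho\ell=4mN$. So Lemma 4.1 applies with $M=mN$. With probability at least $1-2q^{-mN}$,
$$\dim U_y[G]<\ell\quad\text{and}\quad|U'_y[h]|<\ell\qquad\text{for every }y. \tag{1}$$

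**The decoder.** Given $y$, compute the linear space $U_y[G]$ by Gaussian elimination. Encode each of its elements, and output those whose encoding agrees with $y$ in more than $\kappa+5u$ positions.

If $x$ has this much agreement, then $(x,Gx,h(x))\in W_y$ by Corollary 3.2. Hence $x$ lies in $U_y[G]$, so it is output. It also lies in $U'_y[h]$. By (1), the decoder tests fewer than $q^\ell=O_\delta(1)$ messages and outputs fewer than $\ell$. □

It remains to choose $\delta$ and $\kappa$.

*Proof of Theorem 1.1.* We may assume $R+\varepsilon\le1$, since otherwise the decoding radius is negative. Let $\delta$ be the power of $1/2$ with $\varepsilon/20<\delta\le\varepsilon/10$, and let $\kappa=(\lceil R/\delta\rceil+4)u$. Since $u=\delta N$,
$$\kappa-4u\ge RN\qquad\text{and}\qquad\kappa+5u<(R+10\delta)N\le(R+\varepsilon)N\le N .$$
Theorem 5.1 thus gives a code of rate at least $R$. Its decoder finds every message whose encoding agrees with $y$ in at least $(R+\varepsilon)N$ positions. The list size is less than $2/\delta<40/\varepsilon$. The alphabet size is
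$$q^m=(16/\delta^2)^{1/\delta^2}=\exp\big(O(\log(1/\varepsilon)/\varepsilon^2)\big).\qquad\square$$

## 6 Smaller alphabets from blocks of doubling size

Above, each of up to $1/\delta$ blocks costs $\Theta(N)$ check symbols, and this is what forces $m=1/\delta^2$. But once a block has been decoded, we know $f_z$ at additional points and can append these values to the received word. The agreement grows, so Lemma 3.1 can handle a block twice as large. Then only $\log_2(1/\delta)$ blocks are needed. Feeding decoded values back in this way is in the spirit of Feng and Rao [FR93], and pruning after each block follows [GX12].

**Theorem 6.1.** *Theorem 5.1 also holds with $m=2\beta/\delta$, where $\beta=\log_2(1/\delta)$.*

*Proof.* Note that $\beta\ge4$ and $mu=2\beta N$. As $\kappa$ is a multiple of $u$ and $\kappa\le(2^\beta-1)u$, we can split $T$ into blocks $B_1,\dots,B_b$, with $b\le\beta$, such that $|B_i|=2^{i-1}u$ for $i<b$ and $u\le|B_b|\le2^{b-1}u$. In particular,
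$$|B_i|\le u+|B_1|+\dots+|B_{i-1}|\qquad\text{for all }i. \tag{2}$$

**The code.** Identify $(\mathbb F^m)^{B_i}$ with $\mathbb F^{K_i}\times\mathbb F^{4N}$, where $K_i=m|B_i|-4N>0$. Sample uniformly random linear maps $G_i:\mathbb F^{K_i}\to\mathbb F^{4N}$. Call a vector in $(\mathbb F^m)^{B_i}$ *valid* if it has the form $(x_i,G_ix_i)$. Put
$$\rho=2mu,\qquad K=m\kappa-4Nb-\rho\ \ge\ m(\kappa-4u).$$
Independently sample a $(2/\delta)$-wise independent function $h:\mathbb F^K\to\mathbb F^\rho$.

To encode $x\in\mathbb F^K$, cut $(x,h(x))$ into pieces $x_i\in\mathbb F^{K_i}$. Let $z$ have the valid blocks $(x_i,G_ix_i)$, and output $\mathsf{Enc}(z)$. The rate is $K/(mN)\ge(\kappa-4u)/N$.

**The linear checks.** Let $S_i=V\cup B_1\cup\dots\cup B_{i-1}$, so that $|S_i|\le2N$. As $y'$ ranges over the functions $S_i\to\mathbb F^m$, there are at most $q^{2mN}$ spaces $W(y',B_i)$, each of size at most $q^{2N}$. Apply Lemma 4.1(a) for each $i$, with $M=2mN$, check length $4N$ and $\ell=2m$. With probability at least $1-bq^{-2mN}$, every $W(y',B_i)$ contains fewer than $q^{2m}$ valid vectors. Fix maps $G_i$ with this property. The valid vectors of $W(y',B_i)$ form a subspace, so they can be listed efficiently.

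**The decoder.** Start with the single word $y$ on $S_1=V$. In round $i=1,\dots,b$, replace each current word $y':S_i\to\mathbb F^m$ by all its extensions to $S_{i+1}$ by a valid vector of $W(y',B_i)$. At the end there are at most $q^{2mb}=O_\delta(1)$ words. Reading off $(x_1,\dots,x_b)$ from each gives a set $\Lambda_y\subseteq\mathbb F^K\times\mathbb F^\rho$. Output those $x\in\Lambda_y[h]$ whose encoding agrees with $y$ in more than $\kappa+5u$ positions.

For correctness, let $x$ be a message whose $z$ is close to $y$. Suppose the word $y'$ that equals $y$ on $V$ and $z$ on $B_1\cup\dots\cup B_{i-1}$ is present at the start of round $i$, as it is for $i=1$. By (2), it agrees with $f_z$ on more than
$$k+3u+|B_1|+\dots+|B_{i-1}|\ \ge\ k+|B_i|+2u$$
points. By Lemma 3.1, the valid vector $z|_{B_i}$ lies in $W(y',B_i)$, so the correct extension is produced. By induction $(x,h(x))\in\Lambda_y$, and $x$ is output.

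**The list size.** The sets $\Lambda_y$ do not depend on $h$. Since $2b\le2\beta\le u$, each has size at most $q^{2mb}\le q^{\rho/2}$. Apply Lemma 4.1(b) with $M=mN$ and $\ell=2/\delta=4M/\rho$. With probability at least $1-q^{-mN}$, we have $|\Lambda_y[h]|<2/\delta$ for every $y$. □

*Proof of Theorem 1.2.* Choose $\delta$ and $\kappa$ as in the proof of Theorem 1.1, and apply Theorem 6.1. The alphabet size is now
$$q^m=(16/\delta^2)^{2\log_2(1/\delta)/\delta}=\exp\big(O(\log^2(1/\varepsilon)/\varepsilon)\big).\qquad\square$$

One logarithmic factor in this exponent comes from the number of blocks, and the other from the field size. We do not know how to remove either.
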